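# The Number and the Maximal Dimension of Simple Modules for Restricted Lie Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be any finite dimensional restricted Lie algebra over an algebraically closed field of characteristic $p>0$. We ask how many simple modules it has, and how large they can be.

For every $p$-character $\chi$ we identify the Grothendieck group of $U_\chi(\mathfrak g)$, after extending scalars, with the cohomology of an Artin–Schreier local system on the variety of toral elements of $\mathfrak g$. This counts the simple modules. For reductive groups under the standard hypotheses it gives a formula in terms of partial Springer fibres, valid for all good primes.

We then show that the largest dimension of a simple $\mathfrak g$-module is $p^{\frac12(\dim\mathfrak g-\operatorname{ind}\mathfrak g)}$. This proves the first Kac–Weisfeiler conjecture, with no restriction on $\mathfrak g$ or on $p$.

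## 1. Introduction

We first fix notation, then record the results which we borrow, and finally state our own.

### Notations

**1.1.** Throughout, $\mathbb K$ is algebraically closed of characteristic $p>0$ and $\mathfrak g$ is a restricted Lie algebra of dimension $n$. Its enveloping algebra $U$ has the PBW filtration $U_{\le N}$, with $\operatorname{gr}U=S=S(\mathfrak g)$. The symbol of $u\in U$ is $\bar u$. The centre $Z(\mathfrak g)$ of $U$ contains the $p$-centre $Z_p$, generated by the elements $\xi(x)=x^p-x^{[p]}$.

For $\chi\in\mathfrak g^*$ we write $\mathfrak g_\chi$ for the coadjoint stabiliser and $U_\chi(\mathfrak g)$ for the quotient of $U$ by all $\xi(x)-\chi(x)^p$. The index is $\operatorname{ind}\mathfrak g=\min_\chi\dim\mathfrak g_\chi$. Put $d(\mathfrak g)=\frac12(n-\operatorname{ind}\mathfrak g)$, and let $M(\mathfrak g)$ be the maximal dimension of a simple module.

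**1.2.** An operator $y$ on a space $E$ has kernel $E^y$ and image $yE$. When $y^p=0$ we call $E$ *free* if all Jordan blocks have size $p$. Free modules are projective and injective over $\mathbb K[y]/(y^p)$, and any tensor product with a free module is free. By Higman's criterion, $E$ is free exactly when $1\in(\operatorname{ad}y)^{p-1}\operatorname{End}E$.

**Lemma.** *Let $y$ be a derivation of a local commutative algebra $O$ which does not preserve the maximal ideal. Let $y$ act on an $O$-module $E$ by the Leibniz rule, with $y^p=0$ on $O$ and $E$. Then $E$ is free.*

*Proof.* Choose $u$ in the maximal ideal with $y(u)$ a unit. Then $w=y^{p-1}(u^{p-1})$ is a unit killed by $y$, so $y^{p-1}(u^{p-1}/w)=1$. ∎

**1.3.** The following fact is well known.

**Lemma.** *For $e\ge1$ the scheme $\{s\in\mathfrak g:s^{[p]^e}=s\}$ is smooth, with tangent space $[s,\mathfrak g]$ at $s$.*

*Proof.* If $s$ solves the equation modulo a square-zero ideal $J$, then $s^{[p]^e}$ solves it exactly, because the $p$-map is additive on commuting elements and kills $J\otimes\mathfrak g$. The tangent space is $\{v:(\operatorname{ad}s)^{p^e-1}v=v\}=[s,\mathfrak g]$. ∎

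**1.4.** Let $\mathcal T=\{s\in\mathfrak g:s^{[p]}=s\}$ be the variety of toral elements. Fix a prime $\ell\ne p$, put $\Lambda=\overline{\mathbb Q}_\ell$, and choose a non-trivial character $\psi:\mathbb F_p\to\Lambda^\times$. We ignore Tate twists. The variety
$$\mathcal T_\chi=\{(s,\alpha)\in\mathcal T\times\mathbb K:\alpha^p-\alpha=\chi(s)^p\}$$
is a Galois cover of $\mathcal T$, with deck transformations $\sigma_j:\alpha\mapsto\alpha+j$ for $j\in\mathbb F_p$. Let $\mathcal L_\chi$ be the rank one summand of the direct image of $\Lambda$ on which $\sigma_j^*$ acts by $\psi(-j)$.

If $V$ is a finite dimensional $U_\chi(\mathfrak g)$-module, the eigenspaces $\ker(s-\alpha)\subseteq V$ form a vector bundle $\mathcal V$ on $\mathcal T_\chi$. Using the Chern character we define
$$\beta(V)=\sum_{j\in\mathbb F_p}\psi(j)\,\sigma_j^*\operatorname{ch}(\mathcal V)\in H^*(\mathcal T,\mathcal L_\chi).$$

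### Some useful theorems

**1.5.** We write $K_*$ and $K'_*$ for the $K$-theory of vector bundles and of coherent sheaves, always tensored with $\Lambda$. The equivariant theories agree on smooth quasi-projective varieties, and $K'_*$ has localisation sequences [Th1]. We need three further facts about a torus $T$ with representation ring $R(T)$.

(a) Every $T$-variety has a non-empty open subset of the form $T/\Gamma\times Y$, whose equivariant $K'$-theory is $R(\Gamma)\otimes K'_*(Y)$ [Th2].

(b) If $i$ is a closed embedding of smooth $T$-varieties with conormal bundle $\mathcal N$, then $i^*i_*$ is multiplication by $\sum_k(-1)^k[\wedge^k\mathcal N]$ [Th3].

(c) Let $T$ be a maximal torus in a product $H$ of general linear groups, and let $Y$ be a smooth $H$-variety. Then $K^T_*(Y)=K_*^H(Y)\otimes_{R(H)}R(T)$, by the projective bundle theorem [Th1]. Hence $K_*^H(Y)$ is the space of Weyl group invariants in $K_*^T(Y)$.

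**1.6.** By [Za], the rank of $Z(\mathfrak g)$ over $Z_p$ is $p^n/M(\mathfrak g)^2$.

A $Z_p$-submodule of $U^{\oplus k}$ has the same rank as its associated graded module has over $\operatorname{gr}Z_p=\{f^p:f\in S\}$. Indeed, independent symbols lift to independent elements, both in the submodule and in the quotient, and the total ranks agree.

We also use Jacobson's Galois theory. Suppose that a $k$-dimensional $F$-space of derivations of a field $F$ is closed under brackets and $p$th powers, with field of constants $E$. Then $[F:E]=p^k$, and these derivations together with $F$ generate $\operatorname{End}_EF$.

**1.7.** By Block's theorem [Bl], a minimal ideal of a semisimple Lie algebra has the form $\mathfrak s\otimes O$, with $\mathfrak s$ simple and $O=\mathbb K[u_1,\dots,u_k]/(u_i^p)$. Its derivation algebra is $(\operatorname{Der}\mathfrak s\otimes O)\rtimes\operatorname{Der}O$.

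For $p>3$ every simple Lie algebra is classical (exceptional types included), of Cartan type, or Melikian. This is the theorem of Block, Wilson, Strade and Premet [PSt]. The properties which we need are recalled in Section 5.

### Overview of results

**1.8.** Brauer counted the simple modular representations of a finite group by its $p$-regular classes. Our first theorem is an analogue for restricted Lie algebras, with $\beta$ in the role of the Brauer character.

**Theorem A.** *For every $\mathfrak g$ and every $\chi\in\mathfrak g^*$, the classes $\beta(V)$ of the simple $U_\chi(\mathfrak g)$-modules form a basis of $H^*(\mathcal T,\mathcal L_\chi)$. In particular the odd cohomology vanishes, and*
$$|\operatorname{Irr}U_\chi(\mathfrak g)|=\dim H^*(\mathcal T,\mathcal L_\chi)=\sum_i(-1)^i\dim H^i_c(\mathcal T,\mathcal L_\chi).$$

Thus, as $\chi$ varies, the simple modules are counted by the stalks of the Fourier–Deligne transform of the constant sheaf on $\mathcal T$. As far as we know, earlier counts concern special classes of algebras or large primes; see [BF] for a survey and [Sh] for $p>n$. The $K$-theoretic step of our proof is a form of the decomposition theorem of Vezzosi and Vistoli [VV], which we derive directly from Thomason's results.

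For example, let $\mathfrak g$ be the Witt algebra, $p>3$, and let $\chi(\sum a_ix^i\partial)=a_0$. The locus $a_0=0$ in $\mathcal T$ consists of the origin and $p-1$ affine spaces. Its complement is $\mathbb G_m\times\mathbb A^{p-2}$, which contributes $-1$. We recover the $p-1$ simple modules found by Chang [Ch].

**1.9.** Let $G$ be connected reductive and satisfy the standard hypotheses: $p$ is good, the derived group is simply connected, and $\mathfrak g=\operatorname{Lie}G$ has a non-degenerate invariant form. The centraliser of a toral element $s$ is then a Levi factor of a parabolic subgroup $P_s$. Let $\mathfrak n_s$ be the nilradical of $\operatorname{Lie}P_s$ and put
$$\mathcal P_{s,\chi}=\{gP_s\in G/P_s:\chi(\operatorname{Ad}(g)\mathfrak n_s)=0\}.$$

**Corollary.** *For nilpotent $\chi$ we have $|\operatorname{Irr}U_\chi(\mathfrak g)|=\sum_s\dim H^*(\mathcal P_{s,\chi})$, where $s$ runs over the conjugacy classes of toral elements.*

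When $p$ exceeds the Coxeter number, Bezrukavnikov, Mirković and Rumynin obtained the finer count for a fixed central character, proving a conjecture of Lusztig [BMR]. The corollary gives the total number without that bound on $p$.

**1.10.** Our second theorem was conjectured by Kac and Weisfeiler in 1971 [WK].

**Theorem B.** *For every restricted Lie algebra, in every positive characteristic,*
$$M(\mathfrak g)=p^{\frac12(\dim\mathfrak g-\operatorname{ind}\mathfrak g)}.$$

The completely solvable case is in [WK]. Premet and Skryabin proved the lower bound, and equality when some stabiliser is a torus [PSk]. Topley treated centralisers in types $\sf A$ and $\sf C$ [To1], which was our starting point. Other known cases include truncated current algebras [CT], the restricted Melikian algebra [Ma], subalgebras of $\mathfrak{gl}_N$ with $p\gg N$ [MST], and algebras of dimension less than $p$ [Sh].

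Together with Yakimova's index formula [Ya], Theorem B extends the dimension formula of [To1] to centralisers in types $\sf B$ and $\sf D$. The formula can fail for a non-restricted Lie algebra [To2]. However, $M$ is unchanged on passing to a finite dimensional $p$-envelope, so the theorem determines $M$ in that case too.

**1.11.** Theorem A is proved in Section 2, independently of the rest of the paper. In Section 3 we express Theorem B as the vanishing of certain linear forms on the generic stabiliser. Section 4 gives three reductions to smaller algebras, and Sections 5 and 6 show that one of them applies to any minimal counterexample. The classification of simple Lie algebras is used only for Theorem B with $p>3$.

## 2. Counting simple modules

**2.1.** We first reduce Theorem A to $\chi=0$. Let $\hat{\mathfrak g}=\mathfrak g\oplus\mathbb Kc$, with $c$ central and
$$(x+ac)^{[p]}=x^{[p]}+(\chi(x)^p+a^p)c.$$
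Then $U_0(\hat{\mathfrak g})=\prod_{i\in\mathbb F_p}U_{i\chi}(\mathfrak g)$, where $c=i$ in the $i$th factor. The map $(s,\alpha)\mapsto s-\alpha c$ identifies $\mathcal T_\chi$ with the toral variety of $\hat{\mathfrak g}$.

A module over the $i$th factor has class $\sum_j\psi(j)\operatorname{ch}\ker(s-i\alpha-j)$. On this class $\sigma_1^*$ acts by $\psi(-i)$, and for $i=1$ it is the class defined in 1.4. Hence the theorem for $(\hat{\mathfrak g},0)$ implies the theorem for $(\mathfrak g,\chi)$.

**2.2.** Let $G$ be the group scheme of height at most one with Lie algebra $\mathfrak g$. Its representations are the $U_0(\mathfrak g)$-modules. For a smooth quasi-projective $G$-variety $Y$ put
$$IY=\{(s,y)\in\mathcal T\times Y:\text{the vector field }s\text{ vanishes at }y\}.$$
The pull-back to $IY$ of an equivariant bundle $E$ splits into eigenbundles $E_j$ for $s$, where $j\in\mathbb F_p$. The exact functors $E\mapsto E_j$, weighted by $\psi(j)$, give a map
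$$\Theta_Y:K^G_*(Y)\to K_*(IY)$$
which commutes with pull-back.

**Proposition.** *If $G$ acts trivially on $Y$, then $\Theta_Y:K_*^G(Y)\to K_*(\mathcal T\times Y)$ is bijective.*

We write the proof for a point. For general $Y$, multiply every variety in 2.3 and 2.4 by $Y$.

**2.3.** Embed $G$ in $H=GL_N$, with diagonal torus $T$, and put $X=G\backslash H$. This is a smooth affine variety. The stabilisers for the action of $T$ on $X$ lie in the Frobenius kernel of $T$.

Each toral $t\in\operatorname{Lie}T$ defines a maximal ideal $\mathfrak p_t$ of $R(T)\otimes\Lambda$, the kernel of $\lambda\mapsto\psi(d\lambda(t))$. If $\Gamma$ lies in the Frobenius kernel, then $R(\Gamma)\otimes\Lambda$ is the product of the residue fields at the $\mathfrak p_t$ with $t\in\operatorname{Lie}\Gamma$.

Let $X^t$ be the fixed scheme of the infinitesimal subgroup with Lie algebra $\mathbb Kt$ inside the Frobenius kernel. It is smooth, since that subgroup is diagonalisable. Its preimage in $H$ is
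$$P_t=\{h:hth^{-1}\in\mathfrak g\},$$
and $q:P_t\to X^t$ is a $G$-torsor. Let $\mathcal T_{[t]}$ be the open and closed subset of $\mathcal T$ consisting of elements conjugate to $t$ in $\mathfrak{gl}_N$. Then $P_t\to\mathcal T_{[t]}$ is a torsor under the centraliser $H_t$, so $P_t$ is smooth.

**Lemma.** *The map $q^*:K_*^T(X^t)_{\mathfrak p_0}\to K_*^T(P_t)=K_*(P_t/T)$ is bijective.*

*Proof.* The ideal $\mathfrak p_0$ acts nilpotently on the target, so the map is defined. By base change, $q^*q_*$ is pull-back along the action $G\times P_t\to P_t$ followed by push-forward along the projection. A composition series of the local ring $\mathbb K[G]$ filters this functor by $p^n$ copies of the identity. Hence $q^*q_*=p^n$, and it suffices to show that $q_*$ is bijective after localisation.

Use localisation sequences, Noetherian induction on $T$-stable closed subsets, and 1.5(a). These allow us to replace $X^t$ by $T/\Gamma\times\operatorname{Spec}L$ for a field $L$. Its localised $K'$-theory is $K_*(L)$, by forgetting $\Gamma$. The quotient of its preimage by $T$ is an Artinian local scheme whose residue field $L'$ is finite and purely inseparable over $L$. The map $q_*$ becomes the order of $\Gamma$ times the transfer $K_*(L')\to K_*(L)$. For such an extension the transfer is an isomorphism once $p$ is inverted [Qu, §7]. ∎

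**2.4.** *Proof of Proposition 2.2.* We have $K_*^G(H/T)=K_*^T(X)$ and $I(H/T)=\bigsqcup_tP_t/T$. We first show that $\Theta_{H/T}$ is bijective.

Stratify $X$ using 1.5(a). The description of $R(\Gamma)\otimes\Lambda$ shows that $K_*^T(X)$ is the direct sum of its localisations at the $\mathfrak p_t$. It also shows that the localisation of $K_*^T(X\setminus X^t)$ at $\mathfrak p_t$ vanishes. So for $i:X^t\to X$, the map $i_*$ is bijective at $\mathfrak p_t$.

Equivariant bundles on $X^t$ split into $t$-weight spaces. Multiplying the part of weight $j$ by $\psi(j)$ defines a ring automorphism $\tau$ of $K^T_*(X^t)$. It carries the summand at $\mathfrak p_t$ onto the summand at $\mathfrak p_0$. The $t$-component of $\Theta_{H/T}$ is $q^*\tau i^*$, which therefore kills the summands at all other points.

On the summand at $\mathfrak p_t$, the map $q^*\tau$ is bijective by Lemma 2.3. It takes the class in 1.5(b) to a class of rank $\prod_j(1-\psi(j))^{\operatorname{rk}\mathcal N_j}$. This rank is non-zero because $\mathcal N_0=0$, so the class is a unit. Hence $i^*$ is bijective at $\mathfrak p_t$, and $\Theta_{H/T}$ is bijective.

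Finally take invariants under the Weyl group $\mathfrak S_N$, which acts on $H/T$ commuting with $G$. By 1.5(c) the invariants in the source are $K_*^H(X)=K_*^G(\mathrm{pt})$. The stabiliser of $t$ in $\mathfrak S_N$ is the Weyl group of $H_t$, so the invariants in the target are
$$\bigoplus_{[t]}K_*^{H_t}(P_t)=\bigoplus_{[t]}K_*(\mathcal T_{[t]})=K_*(\mathcal T).\qquad∎$$

**2.5.** *Proof of Theorem A.* Let $\chi=0$ and let $G$ act trivially on $Y$. By dévissage, $K_*^G(Y)$ is a free $K_*(Y)$-module on the classes of the simple modules. Proposition 2.2 for a point shows that their images form a basis of $K_0(\mathcal T)\cong CH^*(\mathcal T)\otimes\Lambda$. It remains to see that the cycle class map is bijective.

Choose a homogeneous basis $c_i\in CH^{d_i}(\mathcal T)_{\mathbb Q}$. The Chern character identifies the rational $K$-theory of smooth varieties with rational motivic cohomology, multiplicatively. So Proposition 2.2 says that the motivic cohomology of $\mathcal T\times Y$ is free over that of $Y$ on the $c_i$.

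We use the category of geometric motives over $\mathbb K$ with rational coefficients. It is rigid, is generated by twists of motives $\mathsf M(Y)$ of smooth quasi-projective varieties, and has an $\ell$-adic realisation [CD]. Let $C$ be the cone of
$$(c_i):\mathsf M(\mathcal T)\to\bigoplus_i\mathbb Q(d_i)[2d_i].$$
We have shown that $\operatorname{Hom}(C\otimes\mathsf M(Y),\mathbb Q(a)[b])=0$ for all $Y,a,b$. Hence $\operatorname{End}C=\operatorname{Hom}(C\otimes C^\vee,\mathbb Q)=0$, and $C=0$. On applying the realisation, the cycle classes of the $c_i$ form a basis of $H^*(\mathcal T,\Lambda)$.

The formula with compact supports follows by Poincaré duality, since the theorem also holds for $\psi^{-1}$. ∎

**2.6.** *Proof of Corollary 1.9.* The components of $\mathcal T$ are the conjugacy classes of toral elements. The class of $s$ is an affine bundle over $G/P_s$, with fibres $\operatorname{Ad}(g)(s+\mathfrak n_s)$. The compactly supported cohomology of $\mathcal L_\chi$ on a fibre vanishes unless $\chi$ is constant there, that is, unless $gP_s\in\mathcal P_{s,\chi}$.

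In that case $\chi$ corresponds under the invariant form to a nilpotent element of $\operatorname{Ad}(g)\operatorname{Lie}P_s$. Such an element is orthogonal to $\operatorname{Ad}(g)s$, so the constant is zero. The class of $s$ therefore contributes $H^*(\mathcal P_{s,\chi})$, with an even shift. ∎

## 3. Lifting symmetric invariants

**3.1.** Put $F=\operatorname{Frac}S$, and let $\mathbb L$ be a large algebraically closed extension of $\mathbb K$. A point $\chi\in\mathfrak g^*\otimes\mathbb L$ is *generic* if its coordinates are algebraically independent over $\mathbb K$. Such a point embeds $F$ in $\mathbb L$, and $\mathfrak g_\chi=\mathfrak j\otimes_F\mathbb L$ for a restricted subalgebra $\mathfrak j\subseteq\mathfrak g\otimes F$ of dimension $\operatorname{ind}\mathfrak g$. We often extend scalars without changing notation.

The algebra $\mathfrak j$ is abelian, as in the theorem of Duflo and Vergne. Indeed, let $x,x'\in\mathfrak j$ and let $\partial$ be any derivation of $F$. Differentiating $\chi([x,\cdot])=0$ gives $(\partial\chi)([x,x'])=-\chi([\partial x,x'])=0$.

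**3.2. Lemma.** *We have $M(\mathfrak g)\ge p^{d(\mathfrak g)}$. Equality holds exactly when the differentials $d\bar z$, for $z\in Z(\mathfrak g)$, span $\mathfrak j$.*

*Proof.* The symbols $\bar z$ are invariant, so their differentials span a subspace of $\mathfrak j$, say of dimension $\rho$. These symbols then generate an extension of $F^p$ of degree $p^\rho$. By 1.6, $M(\mathfrak g)^2=p^{n-\rho}$. ∎

**3.3.** Suppose that $a\in U$ and $[\mathfrak g,a]\subseteq U_{\le N}$. Let $c(v)\in S^N(\mathfrak g)$ be the class of $[v,a]$. We call $c$ a *leading cocycle*. It satisfies
$$c([v,w])=v\cdot c(w)-w\cdot c(v),\qquad c(v^{[p]})=v^{p-1}\cdot c(v).\tag{1}$$
Write $c_\chi(v)$ for the value of $c(v)$ at $\chi$.

**Lemma.** *Suppose that $c_\chi(\mathfrak g_\chi)=0$ for a generic $\chi$ and every leading cocycle $c$. Then $M(\mathfrak g)=p^{d(\mathfrak g)}$. The hypothesis holds if $\operatorname{ad}\mathfrak g_\chi$ is a torus.*

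*Proof.* Put $d=d(\mathfrak g)$ and $E=F^{\mathfrak g}$. By 1.6, $[F:E]=p^{2d}$. Because of (1), the formula
$$v(f,h)=(vf+hc(v),\,vh)$$
defines a restricted action on $F\oplus F$ satisfying the Leibniz rule. By hypothesis $\mathfrak j$ acts by zero. So the ring of operators generated by $F$ and $\mathfrak g$ is spanned over $F$ by monomials in $2d$ elements of $\mathfrak g$, with exponents less than $p$.

This ring maps onto $\operatorname{End}_EF$, and by dimensions the map is an isomorphism. The ring is therefore semisimple, so the submodule $F\oplus0$ has a complement $F(f,1)$. This says that $c(v)=-vf$.

Let $\delta$ denote the map $u\mapsto(v\mapsto v\cdot u)$, on $U$ or on $F$. We have proved $\operatorname{gr}(\delta U)\subseteq\delta F$. By 1.6,
$$\operatorname{rank}\delta U\le\dim_{F^p}\delta F=p^n-p^{n-2d}.$$
So $Z(\mathfrak g)=\ker\delta$ has rank at least $p^{n-2d}$, and $M(\mathfrak g)\le p^d$.

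If $\operatorname{ad}\mathfrak g_\chi$ is a torus, then $\mathfrak g_\chi$ is spanned by central elements and elements $x^{[p]}$ with $x\in\mathfrak g_\chi$. The form $c_\chi$ kills the former by definition and the latter by (1). ∎

**3.4.** In characteristic $p$ there need be no equivariant symmetrisation map. For one derivation with vanishing $p$th power there is a substitute. Part (1) below is the infinitesimal form of the periodicity theorem of Almkvist and Fossum [AF].

**Lemma.** *Let $y\in\operatorname{ad}\mathfrak g$ satisfy $y^p=0$.*

1. *Let $J$ be a Jordan block of size $i$ with generator $a$. Then $S^m(J)/a^pS^{m-p}(J)$ is free for $m>p-i$. If $i=p$, then $S(J)$ is the direct sum of $\mathbb K[a^p]$ and a free module.*
2. *There is a $y$-equivariant filtered isomorphism $S\to U$ inducing the identity on associated graded spaces.*

*Proof.* First let $i=p$. For $0<k<p$ the modules $S^kJ$ and $\wedge^kJ$ are summands of $J^{\otimes k}$, hence free. For $m\ge p$ the exact Koszul complex
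$$0\to\wedge^pJ\otimes S^{m-p}J\to\cdots\to J\otimes S^{m-1}J\to S^mJ\to0$$
thus has $p-1$ free middle terms. The syzygy of a non-free block of size $k$ has size $p-k$. Hence $S^mJ$ and $S^{m-p}J$ have the same non-free blocks: one trivial block if $p\mid m$, and none otherwise. When $p\mid m$, the line $\mathbb Ka^m$ is complemented by $yJ\cdot S^{m-1}J$, which must therefore be free. This proves (1) for $i=p$.

Write $R_i=S(J)/(a^p)$ for a block of size $i$. Multiplication by a socle vector gives exact sequences of homogeneous components
$$0\to R_{i+1}^{m-1}\to R_{i+1}^m\to R_i^m\to0.$$
Now (1) follows by descending induction on $i$.

For (2) we lift each $S^m(J)$ equivariantly to $U_{\le m}$. If $m<p$, symmetrise. If $m\ge p$, then $S^m(J)$ is the direct sum of $a^pS^{m-p}(J)$ and a free module. Lift the first summand inductively, using the central element $\xi(a)$, and the second by projectivity. Finally multiply these lifts over the blocks of $\mathfrak g$, in a fixed order. ∎

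**3.5.** Let $\chi$ be generic and let $y\in\operatorname{ad}\mathfrak g_\chi$ satisfy $y^p=0$. By Lemma 3.4(2), symbols of elements of $yU$ lie in $yS$, so they vanish at $\chi$.

Let $c$ be the leading cocycle of $(a,N)$. Since $ya\in yU\cap U_{\le N}=yU_{\le N}$, there is $a'\in U^y$ with $a-a'\in U_{\le N}$. Its leading cocycle $c'$ differs from $c$ by a coboundary, and $c'(yv)=yc'(v)$. Consequently
$$c'_\chi=c_\chi\ \text{ on }\mathfrak g_\chi,\qquad c'_\chi(y\mathfrak g)=0.\tag{2}$$
If $z\in U$ has degree $k$, the Leibniz rule gives $[z,a']\in U_{\le N+k-1}$. Moreover,
$$\text{the class of }[z,a']\text{ in }S^{N+k-1}(\mathfrak g)\text{ has value }c'_\chi(d_\chi\bar z)\text{ at }\chi.\tag{3}$$

## 4. Three reductions

In this section and in Section 6, $\mathfrak g$ is a counterexample to Theorem B of least dimension among all algebraically closed fields of characteristic $p$. The statement does not depend on the $p$-map, and every quotient of a restricted Lie algebra admits a $p$-map.

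**4.1.** The first reduction consists of the abelian and Heisenberg steps of Mackey theory. For their modular versions see [WK] and [Sh], where Scalese's use of them is also described.

**Lemma.** *If $p>2$, then $\operatorname{ad}\mathfrak g$ is semisimple.*

*Proof.* Let $V$ be simple with $\dim V>p^{d(\mathfrak g)}$. Let $\mathfrak a$ be an abelian ideal, let $\lambda\in\mathfrak a^*$ be a weight of $V$, and let $\mathfrak h$ be the stabiliser of $\lambda$, of codimension $k$. The $\lambda$-eigenspace contains a simple module for $\mathfrak h'=\mathfrak h/\ker\lambda$, and this generates $V$. Hence $\dim V\le p^kM(\mathfrak h')$.

The image of $\mathfrak a$ in $\mathfrak h'$ has dimension at most one. By scaling, we can choose a linear form on $\mathfrak h'$ with minimal stabiliser which restricts to $\lambda$. Extend it to $\eta\in\mathfrak g^*$. For the form $\eta([\cdot,\cdot])$ the space $\mathfrak a$ is isotropic, with orthogonal $\mathfrak h$. Hence $d(\mathfrak g)\ge k+d(\mathfrak h')$. Minimality forces $\mathfrak h'=\mathfrak g$. So every abelian ideal lies in the centre $\mathfrak z$, which has dimension at most one and acts faithfully on $V$.

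Suppose that $\mathfrak g/\mathfrak z$ has a non-zero abelian ideal. The centre of its preimage is an abelian ideal of $\mathfrak g$, so equals $\mathfrak z$. The preimage is therefore a Heisenberg algebra $E\oplus\mathbb Kz$, where we may assume that $z$ acts on $V$ as $1$. Put $\mathfrak c=\{x:[x,E]\subseteq E\}$. This is a restricted subalgebra, and $\mathfrak g=E\oplus\mathfrak c$.

Since $p$ is odd, symmetrised quadratic elements give a Lie homomorphism $\theta$ from $\mathfrak c$ to the Weyl algebra $A(E)$, with $[\theta(x),e]=[x,e]$. The operators $x-\theta(x)$ define an action of $\mathfrak c$ on $V$ commuting with $A(E)$. Thus $V$ is a simple $A(E)\otimes U(\mathfrak c)$-module, and
$$\dim V\le p^{\frac12\dim E}M(\mathfrak c)=p^{\frac12\dim E+d(\mathfrak c)}.$$
A general linear form vanishing on $E$ shows that $d(\mathfrak g)\ge\frac12\dim E+d(\mathfrak c)$. This is a contradiction. ∎

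**4.2.** The main reduction passes to a centraliser.

**Proposition.** *Let $\chi$ be generic. There are no $s,y\in\operatorname{ad}\mathfrak g_\chi$ such that $s\ne0$ is semisimple, $y^p=0$, and $s\mathfrak g$ is free for $y$.*

*Proof.* Suppose otherwise. Replacing $s$ by a non-zero toral element of its $p$-envelope replaces $s\mathfrak g$ by a $y$-stable summand. So we may take $s$ toral. Put $\mathfrak q=\mathfrak g^s$ and $\mathfrak m=s\mathfrak g$. Then $\chi(\mathfrak m)=0$, and $\mathfrak g_\chi\subseteq\mathfrak q$ because $\mathfrak g_\chi$ is abelian. It follows that $\mathfrak q_\chi=\mathfrak g_\chi$.

Let $\mathbb K'$ be the algebraic closure of the field generated by the coordinates of $s$. By Lemma 1.3 its transcendence degree over $\mathbb K$ is at most $\dim\mathfrak m$. So $\chi$ has transcendence degree at least $\dim\mathfrak q$ over $\mathbb K'$, and is generic in $\mathfrak q^*$ over that field. By minimality and Lemma 3.2, the vectors $d_\chi\bar z$ with $z\in Z(\mathfrak q)$ span $\mathfrak g_\chi$.

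Let $a_1,\dots,a_l$ generate the Jordan blocks of $y$ on $\mathfrak m$, and put $B=U(\mathfrak q)[\xi(a_1),\dots,\xi(a_l)]$. By Lemma 3.4(1), the module
$$\operatorname{gr}(U/B)=S(\mathfrak q)\otimes\big(S(\mathfrak m)/\mathbb L[a_1^p,\dots,a_l^p]\big)$$
is free. Hence $U/B$ is free, and $U^y\subseteq B+yU$.

Take a leading cocycle $c$, and choose $a'$ as in 3.5. Each $z\in Z(\mathfrak q)$ commutes with $B$ and is killed by $y$, so $[z,a']\in yU$. By (2) and (3), $c_\chi(d_\chi\bar z)=0$. Thus $c_\chi(\mathfrak g_\chi)=0$, and Lemma 3.3 gives a contradiction. ∎

**4.3.** For the two smallest primes we use a construction modelled on the Brauer quotient and the Duflo–Serganova functor.

**Proposition.** *We have $p>3$.*

*Proof.* Suppose $p\le3$. By Lemma 3.3 the abelian algebra $\operatorname{ad}\mathfrak g_\chi$ is not a torus, so it contains $y\ne0$ with $y^p=0$. Work over the algebraic closure $\mathbb K'$ of the field of definition of $y$. Replace $\chi$ by a generic point of $(\mathfrak g^*)^y$ over $\mathbb K'$. It is still generic over $\mathbb K$, since it specialises to the old point. Put
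$$\mathfrak q=\mathfrak g^y/(\mathfrak g^y\cap y\mathfrak g),\qquad A=U^y/(U^y\cap yU).$$
Then $\dim\mathfrak q<n$, and $\chi$ induces a generic point of $\mathfrak q^*$. By Lemma 3.4(2), $\operatorname{gr}A=S^y/(S^y\cap yS)$, and evaluation at $\chi$ is defined on this algebra.

Let $a_i$ generate the blocks of size greater than one, and put $B=U(\mathfrak q)\otimes\mathbb K'[\xi(a_i)]$, which maps to $A$. We claim that $\operatorname{gr}A$ has a homogeneous basis $1=b_1,b_2,\dots,b_\nu$ over $\operatorname{gr}B$, with $p\nmid\nu$ and $b_k^2=0$ for $k>1$.

If all blocks have size $1$ or $p$, Lemma 3.4(1) gives this with $\nu=1$. Otherwise $p=3$ and there are $l\ge1$ blocks $J$ of size two. For each of them $S(J)$ is $\mathbb K'[a^3]\otimes(\mathbb K'\oplus J)$ plus a free module. Also $J\otimes J$ is trivial plus free. So there is one basis element for each even subset of these blocks, linear in each block of the subset, and $\nu=2^{l-1}$. The squares vanish because $S^2J$ is free. This proves the claim.

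It follows that $A$ is a filtered free right $B$-module. For $e\in A$, let $\operatorname{tr}(e)\in B$ be the sum of the diagonal entries of left multiplication by $e$. This map takes commutators into the span $[B,B]$ of commutators. If $\bar e=\sum e_kb_k$, then $\operatorname{tr}(e)$ has degree at most $\deg e$, and its class in that degree is $\nu e_1$.

Take a leading cocycle $c$, choose $a'$ as in 3.5, and put $e=[z,a']\in A$ for $z\in Z(\mathfrak q)$. For every $u\in B$ the element $eu=[z,a'u]$ is a commutator. Hence $e_1\operatorname{gr}B\subseteq\operatorname{gr}[B,B]$. But $B$ is an enveloping algebra, and $[B,B]$ is killed by the reduced trace, so does not have full rank over the $p$-centre. By 1.6, $e_1=0$. Thus $\bar e$ is nilpotent and vanishes at $\chi$.

Lift $z$ to $U(\mathfrak g^y)$ without raising its degree. By (2), $c'_\chi$ induces a linear form on $\mathfrak q$, and by (3) this form kills $d_\chi\bar z$. These differentials span $\mathfrak q_\chi$ by minimality. Since $\mathfrak g_\chi$ maps into $\mathfrak q_\chi$, we obtain $c_\chi(\mathfrak g_\chi)=0$. Lemma 3.3 gives a contradiction. ∎

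## 5. The simple Lie algebras

**5.1.** Let $p>3$ and let $\mathfrak s$ be simple, with $p$-envelope $\mathfrak s_p$ in $\mathfrak d=\operatorname{Der}\mathfrak s$. The next proposition contains what we need from the classification.

**Proposition.**

1. *There exist a non-zero $s\in\mathfrak s_p$, with $s^{p^e}=s$ for some $e\ge1$, and $\mu\in\mathfrak s^*$, such that $\mu(s\mathfrak s)=0$ and $\mu([\cdot,\cdot])$ is non-degenerate on $s\mathfrak s$. If $\mathfrak s$ is classical, we may take $\dim s\mathfrak s$ to be the number of roots.*
2. *If $\mathfrak s$ is not classical, there is a subspace $\mathfrak f\subseteq\mathfrak d$, not containing $\mathfrak s$, with the following property over every extension field. If $y\in\mathfrak d\setminus\mathfrak f$ satisfies $y^p=0$ and commutes with a semisimple $s\in\mathfrak s_p$, then $s\mathfrak s$ is free.*

For classical $\mathfrak s$, take $s$ in a Cartan subalgebra, defined over a finite field and killed by no root. Take $\mu$ zero on the root spaces and non-zero on every coroot. This proves (1) in that case.

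**5.2.** We recall the remaining algebras from [PSt] and [St]. Let $O=O(m;\underline n)$ be a divided power algebra and $W=W(m;\underline n)=\bigoplus O\partial_i$. Types $\sf W$ and $\sf K$ are graded. In types $\sf S$ and $\sf H$, the algebra $\mathfrak s$ is the last derived term of the annihilator in $W$ of a volume or symplectic form $\omega=e^u\omega'$. Here $\omega'$ and $du$ have coefficients in $O$, and $W=O\mathfrak s$. For the natural filtration, $\operatorname{gr}\mathfrak s$ lies between a graded algebra of the same type and its simple last derived term.

The derivations of a graded simple algebra of Cartan type are spanned by its normaliser in $W$ and the $\partial_i^{p^j}$. In type $\sf K$ that normaliser is the full contact algebra [St, Theorem 7.1.2].

For $p=5$ and $m=2$ there is the Melikian algebra $W\oplus O\oplus\widetilde W$. This decomposition is a $\mathbb Z/3$-grading, and the brackets include
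$$[D,f]=Df-2\operatorname{div}(D)f,\qquad[D,\widetilde E]=\widetilde{[D,E]}+2\operatorname{div}(D)\widetilde E,\qquad[f,g]=2(f\widetilde D_g-g\widetilde D_f),$$
where $D_f=\partial_1(f)\partial_2-\partial_2(f)\partial_1$. Its derivations are spanned by the inner ones and the $\partial_i^{p^j}$ [St, Theorem 7.1.4].

**5.3.** *Proof of (1) for graded algebras.* The algebra $W(1;n)$ has a basis $e_\gamma$, $\gamma\in\mathbb F_{p^n}$, with $[e_\gamma,e_\delta]=(\delta-\gamma)e_{\gamma+\delta}$. Here we take $s=\operatorname{ad}e_0$ and $\mu=e_0^*$.

In every other case take $s=\operatorname{ad}t$, where $t=x_1\partial_1-x_2\partial_2$. In types $\sf H$ and $\sf K$ we number the variables so that $x_1,x_2$ are conjugate. Let $\int f$ be the coefficient of the top monomial in $f$. It kills partial derivatives, and the pairing $\int fg$ is non-degenerate. All the forms $\mu$ below are $t$-invariant, so only non-degeneracy needs checking.

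For a $1$-form $\alpha$ put $\mu_\alpha(D)=\int\alpha(D)$. Integration by parts gives
$$\mu_\alpha([D,E])=-\int\big(L_D\alpha+\operatorname{div}(D)\alpha\big)(E).\tag{4}$$

*Types $\sf H$ and $\sf K$.* In terms of generating functions $s\mathfrak s=tO$. The contact bracket is $\{f,g\}+\Delta(f)\partial_mg-\Delta(g)\partial_mf$, where $\Delta=2-\sum_{i<m}x_i\partial_i$. Put $\mu(f)=\int(1+x_1x_2)f$. Integration by parts gives
$$\mu([f,g])=\int\big((\pm t+A\partial_m)f\big)\,g,$$
where $A$ commutes with $t$ and $\partial_m$. In type $\sf H$ the term $A\partial_m$ is absent. Since $A\partial_m$ is nilpotent, $\pm t+A\partial_m$ is invertible on $tO$.

*Type $\sf W$, $m\ge3$ odd.* Take $\mu_\alpha$ with $\alpha=(1+x_1x_2)\omega_K$, where $\omega_K$ is the standard contact form. By (4) the stabiliser consists of contact fields. On these $\mu_\alpha$ is a non-zero multiple of the previous form, so the stabiliser centralises $t$.

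*Type $\sf W$, $m$ even.* Take $\alpha=d(x_1x_2)+x_3dx_4+\dots+x_{m-1}dx_m$. Let $D$ lie in the stabiliser and have $t$-weight $\lambda\ne0$. By (4),
$$\iota_Dd\alpha+d(\alpha(D))+\operatorname{div}(D)\alpha=0.$$
Contracting with $t$ gives $\alpha(D)=0$. The coefficients of $dx_1,dx_2$ then show that $x_1$ and $x_2$ annihilate $\operatorname{div}D$. Such a function has weight zero, so $\operatorname{div}D=0$. Hence $D\in O\partial_1+O\partial_2$ is divergence free and kills $x_1x_2$. It therefore commutes with the Hamiltonian field $t$ of $x_1x_2$, and so $D=0$.

*Type $\sf S$.* The algebra is spanned by the fields $\partial_j(f)\partial_i-\partial_i(f)\partial_j$, so $\mu_\alpha$ vanishes on it exactly when $d\alpha=0$. By (4), the stabiliser of $\mu_\alpha$ preserves $\gamma=d\alpha$ and its divided powers, as well as $\omega=dx_1\cdots dx_m$.

For $m=2r+1$ take $\alpha=x_1x_2dx_3+x_4dx_5+\cdots$. Then $\gamma^{(r)}=\iota_t\omega$. For $m=2r$ take $\alpha=(x_1+x_1^{(2)}x_2)dx_2+x_3dx_4+\cdots$. Then $\gamma^{(r)}=(1+x_1x_2)\omega$ and $d(x_1x_2)\wedge\gamma^{(r-1)}=\iota_t\omega$. In both cases the stabiliser centralises $t$.

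*Melikian type.* Put $\mu(\widetilde E)=\int\det(t,E)$, with $\mu$ zero on $W\oplus O$. The only non-zero pairings are
$$\mu([D,\widetilde E])=\int\det([t,D],E),\qquad\mu([f,g])=4\int f\,t(g).$$
Both are non-degenerate on the sum of the non-zero weight spaces.

**5.4.** *Proof of (1) in general.* Lift $t\in\operatorname{gr}_0\mathfrak s$ to $x\in\mathfrak s_{(0)}$, and let $s$ be the semisimple part of $\operatorname{ad}x$. It induces $\operatorname{ad}t$ on $\operatorname{gr}\mathfrak s$, so $s^p=s$.

Split the filtration $s$-equivariantly and rescale the summands. This gives a polynomial family of brackets $[\cdot,\cdot]_\epsilon$, isomorphic to $\mathfrak s$ for $\epsilon\ne0$ and to $\operatorname{gr}\mathfrak s$ for $\epsilon=0$, compatibly with $s$. The space $[t,\operatorname{gr}\mathfrak s]$ lies in the graded simple ideal. So 5.3 gives non-degeneracy at $\epsilon=0$, and hence at some $\epsilon\ne0$. ∎

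**5.5.** For part (2) we need $\mathfrak d$ to act on $O$ by derivations, extending the action of $\mathfrak s$ and respecting $p$th powers. For graded algebras of Cartan type this was recalled in 5.2. For the others see [Sk]; here is a short argument.

Let $\mathfrak h\subseteq\mathfrak d$ be the restricted subalgebra preserving the filtration. A derivation of $\operatorname{gr}\mathfrak s$ is determined by its restriction to the simple ideal. So a leading term of negative degree is a combination of the $\partial_i^{p^j}$, and each of these is the leading term of an element of $\mathfrak s_p$. Hence $\mathfrak d=\mathfrak s_p+\mathfrak h$.

Leading terms also identify $\mathfrak s_p$ with the $p$-envelope of $\mathfrak s$ in $\operatorname{Der}O$. It acts transitively, and the stabiliser of the maximal ideal is $\mathfrak s_p\cap\mathfrak h$. Thus $O$ is coinduced from the trivial module of that stabiliser, and
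$$O=\operatorname{Hom}_{U_0(\mathfrak h)}(U_0(\mathfrak d),\mathbb K).$$
This gives the action, which normalises $W=O\mathfrak s$.

**5.6.** *Proof of (2).* In Cartan type let $\mathfrak f$ be the stabiliser of the maximal ideal of $O$. By Lemma 1.2, an element $y$ as in (2) acts freely on every $O$-module with a compatible restricted $\mathfrak d$-action. The functor $E\mapsto sE$ is exact, takes $E$ to a $y$-stable summand, and kills subquotients on which $\mathfrak s$ acts trivially.

Type $\sf W$ is immediate. So is type $\sf K$, because the full contact algebra is such an $O$-module, of rank one, and contains $\mathfrak s$ as an ideal.

In type $\sf S$ let $\operatorname{div}:W\to O$ be the divergence for $\omega$. It is determined by $\operatorname{div}(fD)=Df$ for $D\in\mathfrak s$. Hence it is $\mathfrak d$-equivariant, and $\mathfrak s$ acts trivially on its cokernel. Since $\mathfrak s$ is an ideal of its kernel, we obtain an exact sequence
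$$0\to s\mathfrak s\to sW\to sO\to0.$$
The last two terms are free, so the first is.

In type $\sf H$ use the divergence for the top divided power of $\omega$, which is equivariant for the same reason. Then
$$D\wedge E\mapsto[D,E]+\operatorname{div}(D)E-\operatorname{div}(E)D$$
is an equivariant map $\wedge^2_OW\to W$. Up to sign it takes $f\omega^{-1}$, for $f\in Oe^u$, to the Hamiltonian field of $f$.

These bivectors form an $\mathfrak s$-stable rank one summand $\mathcal M$ of the coinduced $O$-module $\wedge^2_OW$. Its fibre is the line of invariants of $\mathfrak s_{(0)}$, which acts through the symplectic algebra. This line is $\mathfrak h$-stable, so $\mathcal M$ is $\mathfrak d$-stable. The kernel of $\mathcal M\to W$ consists of constants, and the image contains $\mathfrak s$ as an ideal. Hence $s\mathfrak s\cong s\mathcal M$ is free.

For a Melikian algebra use the natural grading, in which $\partial_i$ has degree $-3$. Let $\mathfrak f$ be the sum of the components of $\mathfrak d$ of degree greater than $-3$. The lowest term of $y\notin\mathfrak f$ is $y_0=c_1\partial_1^{p^j}+c_2\partial_2^{p^j}\ne0$, and $y_0^p=0$. By Lemma 1.2 it acts freely on each of the five copies of $O$ making up $\mathfrak s$. Since $\operatorname{rank}y^{p-1}\ge\operatorname{rank}y_0^{p-1}$, the whole of $\mathfrak s$ is free for $y$. ∎

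## 6. The first Kac–Weisfeiler conjecture

**6.1.** We return to the minimal counterexample $\mathfrak g$. By Section 4 we have $p>3$, and $\bar{\mathfrak g}=\operatorname{ad}\mathfrak g$ is semisimple. We shall construct a pair $(s,y)$ forbidden by Proposition 4.2. Let $\chi$ be the tautological generic point over $F$.

Put $\mathfrak a_0=\operatorname{ad}\mathfrak j$, and let $\mathfrak a_{i+1}$ be the $F$-span of the $p$th powers of elements of $\mathfrak a_i$. This descending chain stabilises at a torus $\mathfrak t$. By Lemma 3.3, $\mathfrak t\ne\mathfrak a_0$. Let $\mathfrak a$ be the last term different from $\mathfrak t$.

Choose a basis $t_i$ of $\mathfrak t$ and extend it by vectors $b_j$ to a basis of $\mathfrak a$. Write $b_j^p=\sum_i\nu_{ji}t_i^p$ with $\nu_{ji}\in F$. Define
$$y_j=b_j-\sum_i\nu_{ji}^{1/p}t_i,\qquad y=\sum_ju_jy_j,$$
where the $u_j\in\mathbb L$ are algebraically independent over $F$. Then $y\in\operatorname{ad}\mathfrak g_\chi$ and $y^p=0$.

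**Lemma.** *The smallest $\mathbb K$-subspace $\mathfrak i\subseteq\bar{\mathfrak g}$ with $y\in\mathfrak i\otimes\mathbb L$ is a non-zero ideal.*

*Proof.* We make two observations.

First, no non-zero $t\in\mathfrak t\otimes\mathbb L$ has the form $[y,A]$ with $A\in\operatorname{End}\mathfrak g$. Otherwise, compressing $A$ to the eigenspace of $t$ with eigenvalue $\lambda\ne0$ gives $(\operatorname{ad}y)^{p-1}(A^{p-1})=-\lambda^{p-1}$. Then $t\mathfrak g$ is free, contrary to Proposition 4.2.

Second, let $\partial$ be a derivation of a field containing the entries of $y$. Then $\partial y\in[y,\operatorname{End}\mathfrak g]$. Indeed $y=PJP^{-1}$ over that field, with $J$ a nilpotent Jordan matrix, and so $\partial y=[(\partial P)P^{-1},y]$.

If some $\nu_{ji}^{1/p}$ is not in $F$, the field which they generate has a non-zero $F$-derivation $\partial$. Extend it by $\partial u_j=0$. Then $\partial y$ is a non-zero element of $\mathfrak t\otimes\mathbb L$, contradicting the two observations. So all $y_j$ lie in $\mathfrak a$.

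For $v\in\mathfrak g$ let $\partial_v$ be the derivation of $F$ given by the adjoint action. The operator $D_v=\partial_v+\operatorname{ad}v$ is a derivation of $\mathfrak g\otimes F$ with $\chi\circ D_v=\partial_v\circ\chi$, so it preserves $\mathfrak j$. It also induces a derivation of $\operatorname{End}(\mathfrak g)\otimes F$. For $x\in\mathfrak a_0$ we have $D_v(x^p)=(\operatorname{ad}x)^{p-1}D_vx=0$, since $\mathfrak a_0$ is abelian. Thus $D_v$ preserves $\mathfrak a$.

Write $D_vy_j=\sum_k\kappa_{jk}y_k+t'_j$ with $t'_j\in\mathfrak t$. Extend $\partial_v$ by $\partial_vu_k=-\sum_ju_j\kappa_{jk}$. Then
$$\sum_ju_jt'_j=\partial_vy+[\operatorname{ad}v,y]\in[y,\operatorname{End}\mathfrak g].$$
By the first observation this element is zero. Hence $[\operatorname{ad}v,y]=-\partial_vy\in\mathfrak i\otimes\mathbb L$. The minimality of $\mathfrak i$ now gives $[\operatorname{ad}v,\mathfrak i]\subseteq\mathfrak i$. ∎

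**6.2.** Choose a minimal ideal $I=\mathfrak s\otimes O$ of $\bar{\mathfrak g}$ inside $\mathfrak i$, as in 1.7. Its $p$-envelope $I_p\subseteq\bar{\mathfrak g}$ satisfies $[I_p,\bar{\mathfrak g}]\subseteq I$. It acts faithfully on $I$, since the kernel would be an abelian ideal. So $I_p\subseteq\mathfrak s_p\otimes O$. We write $x(0)$ for the reduction of $x\in\operatorname{Der}\mathfrak s\otimes O$ modulo the maximal ideal of $O$.

Let $s_0$ and $\mu$ be given by Proposition 5.1(1).

**Lemma.** *There is a semisimple $s\in(I_p\otimes\mathbb L)\cap\operatorname{ad}\mathfrak g_\chi$ with $\dim s(0)\mathfrak s=\dim s_0\mathfrak s$.*

*Proof.* Put $s_1=s_0\otimes1\in I_p$. Let $\int$ be the coefficient of the top monomial of $O$. Extend $\mu\otimes\int$ from $I$ to $\bar{\mathfrak g}$, and pull it back to $\chi_1\in\mathfrak g^*$. Since $s_1\mathfrak g\cong s_0\mathfrak s\otimes O$, the element $s_1$ fixes $\chi_1$, and $\chi_1([\cdot,\cdot])$ is non-degenerate on $s_1\mathfrak g$.

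Let $\mathcal C$ be the component through $s_1$ of the smooth variety $\{s\in I_p:s^{p^e}=s\}$. Its tangent space at $s_1$ is $[s_1,I_p]\cong s_1\mathfrak g$. The pairs $(s,\eta)\in\mathcal C\times\mathfrak g^*$ with $\eta\circ s=0$ form a vector bundle over $\mathcal C$, with total space of dimension $n$.

By the non-degeneracy above, the projection to $\mathfrak g^*$ has injective differential at $(s_1,\chi_1)$. It is therefore dominant, so some $s\in\mathcal C(\mathbb L)$ fixes $\chi$. Finally, the rank of the idempotent $s(0)^{p^e-1}$ is constant on $\mathcal C$. ∎

**6.3.** *Proof of Theorem B.* The elements $s$ and $y$ commute, since $\mathfrak g_\chi$ is abelian. Moreover $s\ne0$, and $s\mathfrak g\cong[s,I]$ as $y$-modules. By Proposition 4.2 it suffices to show that $[s,I]$ is free.

Let $\pi:\bar{\mathfrak g}\to\operatorname{Der}O$ be the projection from 1.7. Since $I$ is minimal, $O$ has no proper non-zero $\pi(\bar{\mathfrak g})$-stable ideal.

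Suppose first that $\pi(\mathfrak i)\ne0$. The ideal of $O$ generated by $\pi(\mathfrak i)(O)$ is stable and non-zero, so equals $O$. Thus some element of $\mathfrak i$ does not preserve the maximal ideal. By the definition of $\mathfrak i$, neither does $y$. Lemma 1.2 shows that $I$ is free, and so is its summand $[s,I]$.

Now suppose that $\pi(\mathfrak i)=0$. Then $x\mapsto x(0)$ maps $\mathfrak i$ onto a subspace of $\operatorname{Der}\mathfrak s$ containing $\mathfrak s$. By the definition of $\mathfrak i$, the element $y(0)$ lies in no subspace defined over $\mathbb K$ which fails to contain $\mathfrak s$. In particular it is a non-zero nilpotent derivation commuting with $s(0)$.

If $\mathfrak s$ were classical, $\operatorname{Der}\mathfrak s$ would be the Lie algebra of the adjoint group. The semisimple element $s(0)$ would lie in the Lie algebra of a maximal torus. By Lemma 6.2 no root would vanish on it, so its centraliser would be that torus. This contradicts the existence of $y(0)$.

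Thus $\mathfrak s$ is not classical, and $y(0)\notin\mathfrak f$. By Proposition 5.1(2), $s(0)\mathfrak s$ is free for $y(0)$. The powers of the maximal ideal of $O$ filter $[s,I]$, with quotients which are direct sums of copies of this module. Hence $[s,I]$ is free.

In both cases we contradict Proposition 4.2, so no counterexample exists. ∎
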